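\documentclass[12pt]{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\def\G{\Gamma}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\e{\varepsilon}
\def\SQ{\mathcal S}
\def\dist{\operatorname{dist}}
\def\ran{\operatorname{ran}}

\title{Additive $\ell^p$-dimension and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
{\bf We settle the problem, originating with Gromov, of whether there is an $\ell^p$ version of the von Neumann dimension that is additive on short exact sequences. Let $\G$ be a countable group and let $1<p<\infty$, $p\neq2$. Such a dimension exists for the invariant subquotients of the spaces $\ell^p(\G)^n$ if and only if $\G$ is amenable.

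For amenable groups we construct an exact functor from these modules to Hilbert modules. For every non-amenable group we construct one of these modules, $W$, which is isomorphic to $W\oplus\ell^p(\G)$.}
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about measuring the size of the translation invariant subspaces of $\ell^p(\G)^n$ and of their quotients, where $\G$ is a countable group. For $p=2$ this is done by the von Neumann dimension. It gives $\ell^2(\G)$ the value $1$ and, for every exact sequence
\begin{equation}\label{ext}
0\longrightarrow X'\longrightarrow X\longrightarrow X''\longrightarrow 0,
\end{equation}
the dimension of $X$ is the sum of those of $X'$ and $X''$. For Hilbert modules (\ref{ext}) always splits. For $p\ne2$ it need not split, $X$ is only a twisted sum of $X'$ and $X''$, and there is no projection whose trace one could take.

The search for an $\ell^p$-dimension goes back to Gromov \cite[p.~353]{gromov}. Gournay \cite{go1,go2} introduced one for amenable groups. Hayes \cite{h1,h2} introduced one for sofic groups and proved that it is subadditive on (\ref{ext}) and that it has the expected value on $\ell^p(\G)^n$ when $p\leq2$. There are also negative results. Gaboriau observed, using Euler characteristics, that certain non-amenable groups admit no normalized dimension additive on exact sequences; see \cite{go1,mp}. Monod and Petersen \cite{mp} showed that for $p>2$ one cannot retain all the properties of the von Neumann dimension if $\G$ has an infinite elementary amenable subgroup. They expressed doubts that any reasonable $\ell^p$-dimension exists for large $p$.

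We determine exactly when additivity can be achieved. Write $\SQ_p$ for the class of $\G$-modules isomorphic to some $Y/Z$, where $Z\subset Y\subset\ell^p(\G)^n$ are closed invariant subspaces and $n$ is finite.

\begin{definition}
A \emph{dimension} on a subclass of $\SQ_p$ containing $\ell^p(\G)$ is an isomorphism invariant $d$, with values in $[0,\infty)$, such that $d(\ell^p(\G))=1$ and $d(X)=d(X')+d(X'')$ for every exact sequence (\ref{ext}) in that class.
\end{definition}

\begin{theorem}\label{main}
Let $\G$ be a countable group and let $1<p<\infty$, $p\neq 2$. The following are equivalent.
\begin{itemize}
\item[(a)] $\G$ is amenable.
\item[(b)] There is a dimension on $\SQ_p$.
\item[(c)] There is a dimension on the class of closed invariant subspaces of the spaces $\ell^p(\G)^n$.
\item[(d)] No $W\in\SQ_p$ is isomorphic to $W\oplus\ell^p(\G)$.
\end{itemize}
\end{theorem}

The paper is organized as follows. Section~1 fixes the notation.

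Section~2 treats amenable groups. For $p<2$ the dimension of a subspace will be the von Neumann dimension of its closure in $\ell^2(\G)^n$, a number that appears in \cite{h1} as a lower bound for Hayes' invariant. We show that the Hilbert module attached in this way to a quotient $Y/Z$ can be recovered from the abstract module $Y/Z$, by adding translates with random signs. This method of passing from $\ell^p$ to $\ell^2$ is in the spirit of Herz's theorem on convolution operators \cite{herz}.

In Section~3 we prove that, for every non-amenable group and every $1\leq p<2$, some $\ell^p(\G)^{2n}$ is isomorphic to a closed invariant subspace of $\ell^p(\G)^n$. The algebraic precedent is the theorem of Bartholdi \cite{bar} that over the group algebra of a non-amenable group some free module of finite rank embeds into one of smaller rank. We need an embedding which is bounded below. It is obtained from Tanner's construction of codes on graphs \cite{tanner}, with an almost Euclidean subspace of $\ell^1$ as the local code. That combination was used on finite graphs by Guruswami, Lee and Razborov \cite{glr}.

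We leave open whether amenable groups admit a dimension on $\SQ_1$, and whether our dimension extends to twisted sums lying outside $\SQ_p$.

\section{Preliminaries}

\subsection{Modules and extensions}
Scalars are complex. A \emph{module} is a Banach space on which $\G$ acts by linear isometries. Submodules are closed, and a \emph{homomorphism} is a bounded equivariant linear map. Isomorphisms need not be isometric. If (\ref{ext}) is an exact sequence of homomorphisms, the open mapping theorem identifies $X'$ with a submodule of $X$ and $X''$ with the corresponding quotient.

We put $[n]=\{1,\dots,n\}$ and regard $\ell^p(\G)^n$ as $\ell^p(\G\times[n])$, with the action $(gy)(h,i)=y(g^{-1}h,i)$. A homomorphism between two such spaces is of \emph{finite type} if it is given by a matrix of right convolutions by finitely supported functions. It then acts on every $\ell^r$, and its transpose is also of finite type.

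Throughout, $q$ is the exponent conjugate to $p$. Duality and annihilators refer to the bilinear pairing $\langle y,\eta\rangle=\sum_t y(t)\eta(t)$, which is $\G$-invariant. The class $\SQ_p$ is stable under submodules, quotients and finite direct sums. For $1<p<\infty$ we have $(Y/Z)^*=Z^\perp/Y^\perp$, so duality exchanges $\SQ_p$ and $\SQ_q$. It also preserves exactness.

\subsection{The von Neumann dimension}
If $H$ is a submodule of $\ell^2(\G)^n$ with orthogonal projection $P_H$, then
$$
\dim_\G H=\sum_{i=1}^n(P_H\delta_{(e,i)})(e,i).
$$
We use the following standard facts; see \cite[Chapter 1]{luck}. The number $\dim_\G H$ is invariant under isomorphisms and under complex conjugation, and it vanishes only for $H=0$. It is continuous along increasing unions. One has $\dim_\G(H/K)=\dim_\G H-\dim_\G K$ and, for every homomorphism $T$ from $H$ to another such module,
$$
\dim_\G H=\dim_\G\ker T+\dim_\G\overline{\ran T}.
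$$

Given a submodule $Y\subset\ell^p(\G)^n$, we write
$$
Y_2=\text{the closure of } Y\cap\ell^2(\G)^n \text{ in }\ell^2(\G)^n.
$$
Thus $Y_2$ is the $\ell^2$-closure of $Y$ if $p<2$, while $Y_2=Y\cap\ell^2(\G)^n$ if $p>2$. In the latter case $Y=Y^{\perp\perp}$ shows that
\begin{equation}\label{ann}
Y_2\text{ and }(Y^\perp)_2\text{ are the annihilators of each other in }\ell^2(\G)^n.
\end{equation}

\section{The amenable case}

In this Section $\G$ is amenable. We fix a F\o lner sequence $(F_k)$, chosen so that $|F_kK|/|F_k|\to1$ for every nonempty finite set $K\subset\G$.

\subsection{Random sums of translates}
Let $1<p<2$ and let $(\e_g)_{g\in\G}$ be independent symmetric random signs. For any module $X$ and $x\in X$ we set
$$
[x]_X=\limsup_{k\to\infty}\Big(\frac1{|F_k|}\,\E\Big\|\sum_{g\in F_k}\e_g\,gx\Big\|_X^p\Big)^{1/p}.
$$
This functional is homogeneous and subadditive, with values in $[0,\infty]$. It involves nothing but the norm and the action, so every homomorphism $T:X\to X'$ satisfies
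\begin{equation}\label{natural}
[Tx]_{X'}\leq\|T\|\,[x]_X.
\end{equation}
The next lemma identifies it on $\SQ_p$. We denote by $\dist_2$ the distance in $\ell^2(\G)^n$ and by $B_q$ the constant in Khintchine's inequality $(\E|\sum\e_ga_g|^q)^{1/q}\leq B_q(\sum|a_g|^2)^{1/2}$.

\begin{lemma}\label{key}
Let $1<p<2$ and let $Z\subset Y\subset\ell^p(\G)^n$ be submodules. For every $y\in Y$,
$$
B_q^{-1}\dist_2(y,Z_2)\leq[y+Z]_{Y/Z}\leq n^{1/p-1/2}\dist_2(y,Z_2).
$$
\end{lemma}

\begin{proof}
We start with the upper estimate. Let $u\in\ell^p(\G)^n$ and let $F\subset\G$ be finite. As $p<2$,
\begin{equation}\label{square}
\E\Big\|\sum_{g\in F}\e_g\,gu\Big\|_p^p\leq\sum_{t\in\G\times[n]}\Big(\sum_{g\in F}|(gu)(t)|^2\Big)^{p/2}.
\end{equation}
The right-hand side is at most $\sum_t\sum_{g\in F}|(gu)(t)|^p=|F|\,\|u\|_p^p$. Hence $[u]\leq\|u\|_p$, the bracket being computed in $\ell^p(\G)^n$.

If $u$ is supported in $K\times[n]$, with $K$ finite and nonempty, only the points $t\in FK\times[n]$ contribute to (\ref{square}). By H\"older's inequality its right-hand side is then at most
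$$
\big(n|FK|\big)^{1-p/2}\big(|F|\,\|u\|_2^2\big)^{p/2}.
$$
Taking $F=F_k$ we get $[u]\leq n^{1/p-1/2}\|u\|_2$ for finitely supported $u$. Both sides of this inequality are seminorms continuous for $\|\cdot\|_p$, so it holds on all of $\ell^p(\G)^n$. Therefore
$$
[y+Z]_{Y/Z}\leq[y-z]\leq n^{1/p-1/2}\|y-z\|_2\qquad(z\in Z).
$$
Since $Z$ is dense in $Z_2$, the upper estimate follows.

For the lower one, choose $\eta\in\ell^2(\G)^n$ annihilating $Z_2$, with $\|\eta\|_2\leq1$ and $\langle y,\eta\rangle=\dist_2(y,Z_2)$. As $q>2$, the vector $\eta$ belongs to $\ell^q(\G)^n$, and all its translates annihilate $Z$. Consider the random vectors
$$
U=\sum_{g\in F}\e_g\,gy\in Y,\qquad V=\sum_{g\in F}\e_g\,g\eta\in Z^\perp.
$$
We have $\E\langle U,V\rangle=\sum_{g\in F}\langle gy,g\eta\rangle=|F|\langle y,\eta\rangle$. The numbers $\sigma(t)=\sum_{g\in F}|(g\eta)(t)|^2$ are at most $1$ and their sum is at most $|F|$. Hence
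$$
\E\|V\|_q^q\leq B_q^q\sum_t\sigma(t)^{q/2}\leq B_q^q|F|.
$$
Since $|\langle U,V\rangle|\leq\|U+Z\|_{Y/Z}\|V\|_q$, H\"older's inequality gives
$$
|F|\dist_2(y,Z_2)\leq\big(\E\|U+Z\|_{Y/Z}^p\big)^{1/p}\,B_q|F|^{1/q}.
$$
Divide by $|F|$ and let $F$ run through the F\o lner sequence.
\end{proof}

\subsection{From $\ell^p$ to $\ell^2$}
For a subquotient $X=Y/Z$ of $\ell^p(\G)^n$ we put $X_2=Y_2/Z_2$.

\begin{theorem}\label{functor}
Let $\G$ be amenable and $1<p<\infty$. Every homomorphism $T:X\to X'$ between subquotients of the spaces $\ell^p(\G)^n$ induces a homomorphism $T_2:X_2\to X_2'$. This assignment preserves identities, compositions and short exact sequences. Consequently
\begin{equation}\label{dp}
d_p(Y/Z)=\dim_\G Y_2-\dim_\G Z_2
\end{equation}
depends only on the isomorphism class of $Y/Z$, and it defines a dimension on $\SQ_p$. Moreover $d_q(X^*)=d_p(X)$.
\end{theorem}

\begin{proof}
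There is nothing to prove for $p=2$. Suppose $p<2$. The natural homomorphism $j_X:Y/Z\to Y_2/Z_2$ has dense range, and Lemma~\ref{key} says that $\|j_Xx\|$ and $[x]_X$ are equivalent seminorms on $X$. By (\ref{natural}) there is a constant $C$ such that
$$
\|j_{X'}Tx\|\leq C\|j_Xx\|\qquad(x\in X).
$$
So there is a unique bounded operator $T_2$ with $T_2j_X=j_{X'}T$. It is equivariant by density. Uniqueness shows that identities and compositions are preserved, and hence so are isomorphisms.

Now take an exact sequence (\ref{ext}) with $X=Y/Z$, and let $V$ be the preimage in $Y$ of the range of $X'\to X$. Then (\ref{ext}) is isomorphic to the canonical sequence
$$
0\longrightarrow V/Z\longrightarrow Y/Z\longrightarrow Y/V\longrightarrow0.
$$
By uniqueness again, the latter is sent to the canonical sequence
$$
0\longrightarrow V_2/Z_2\longrightarrow Y_2/Z_2\longrightarrow Y_2/V_2\longrightarrow0,
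$$
which is exact.

Suppose $p>2$. By (\ref{ann}), the module $X_2=Y_2/Z_2$ is the dual of $(X^*)_2=(Z^\perp)_2/(Y^\perp)_2$. We define $T_2$ as the transpose of $(T^*)_2$, and the required properties follow from those for the exponent $q$.

In all cases $d_p(X)=\dim_\G X_2$. Invariance, additivity and normalization are thus inherited from $\dim_\G$. The last assertion follows from (\ref{ann}), because the annihilator of $H\subset\ell^2(\G)^n$ has von Neumann dimension $n-\dim_\G H$.
\end{proof}

\subsection{Further properties}
Some other features of the von Neumann dimension survive, and which ones do depends on the side of $2$ on which $p$ lies.

\begin{corollary}
Let $\G$ be amenable.
\begin{itemize}
\item[(a)] Let $1<p<2$. Every nonzero submodule of $\ell^p(\G)^n$ has positive dimension, and $d_p$ is continuous along increasing sequences of submodules. If a homomorphism $X\to X'$ in $\SQ_p$ has dense range, then $d_p(X')\leq d_p(X)$.
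\item[(b)] Let $2<p<\infty$. Every proper submodule of $\ell^p(\G)^n$ has dimension less than $n$, and $d_p$ is continuous along decreasing sequences of submodules. If a homomorphism $X\to X'$ in $\SQ_p$ is injective, then $d_p(X)\leq d_p(X')$.
\end{itemize}
\end{corollary}

\begin{proof}
In (a) we have $Y\subset Y_2$, and passing to $\ell^2$-closures commutes with closed increasing unions. If $T$ has dense range, so does $T_2$, because $T_2j_X=j_{X'}T$. Part (b) is the dual statement.
\end{proof}

The dimension $d_p$ also assigns the expected Betti numbers to $\ell^p$-homology.

\begin{corollary}
Let $\G$ be amenable and let
$$
\ell^p(\G)^l\stackrel{S}{\longrightarrow}\ell^p(\G)^m\stackrel{T}{\longrightarrow}\ell^p(\G)^n
$$
be of finite type, with $TS=0$. Then $d_p(\ker T/\overline{\ran S})$ is independent of $p\in(1,\infty)$.
\end{corollary}

\begin{proof}
We indicate by a superscript the exponent of the space on which a map acts. We first recall the well-known counting argument showing that the closure $H$ of the finitely supported vectors of $\ker T^{(2)}$ is all of $\ker T^{(2)}$.

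If $E$ is a subspace of a Hilbert submodule $L$ and is supported over a finite set $F\subset\G$, then $\dim_\C E\leq|F|\dim_\G L$. Indeed, the right-hand side is the trace of the compression of $P_L$ to the vectors supported over $F$. There is a finite set $K$ such that $T$ sends vectors supported over $F$ to vectors supported over $FK$. The rank-nullity formula for this restriction of $T$ gives
$$
m|F|\leq|F|\dim_\G H+|FK|\dim_\G\overline{\ran T^{(2)}}.
$$
Taking $F=F_k$ we get $\dim_\G H\geq\dim_\G\ker T^{(2)}$, so $H=\ker T^{(2)}$.

It follows that $(\ker T^{(p)})_2=\ker T^{(2)}$ for every $p$. Apply this to the transpose of $S$ on $\ell^q$ and use (\ref{ann}) to get $(\overline{\ran S^{(p)}})_2=\overline{\ran S^{(2)}}$. Now use (\ref{dp}).
\end{proof}

\section{Non-amenable groups}

From now on $\G$ is not amenable. For $v\in\C^D$ we use the normalized norms
$$
|v|_r=\Big(\frac1D\sum_{i=1}^D|v_i|^r\Big)^{1/r},
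$$
which increase with $r$. If $v$ has at most $\delta D$ nonzero coordinates, H\"older's inequality gives
\begin{equation}\label{sparse}
|v|_p\leq\delta^{1/p-1/2}|v|_2\qquad(1\leq p\leq2).
\end{equation}

\subsection{Two ways of grouping the coordinates}
Let $s_1,\dots,s_D\in\G$, with repetitions allowed. We think of $(g,i)\in\G\times[D]$ as an edge of a bipartite graph, with left end $g$ and right end $gs_i$. The edges with left end $g$ are the pairs $(g,i)$, and those with right end $g$ are the pairs $(gs_i^{-1},i)$. The following lemma is a standard consequence of the theorems of Kesten and Hall.

\begin{lemma}\label{orient}
For every $\delta\in(0,1)$ there are $D\geq4$, elements $s_1,\dots,s_D$ of $\G$ and a partition $\G\times[D]=A\cup B$ with the following property. Each $g\in\G$ is the left end of at most $\delta D$ edges of $A$ and the right end of at most $\delta D$ edges of $B$.
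\end{lemma}

\begin{proof}
Let $(\rho_sf)(h)=f(hs^{-1})$ on $\ell^2(\G)$. By Kesten's criterion \cite{kesten}, there is a finite set $S\subset\G$ such that $|S|^{-1}\sum_{s\in S}\rho_s$ has norm less than $1$. A sufficiently high power of this operator has the form $D^{-1}\sum_{i\leq D}\rho_{s_i}$, with $D\geq\max(4,1/\delta)$ and norm at most $\delta$. Put $r=\lfloor\delta D\rfloor$, so that $r\geq\delta D/2$.

Let $U$ be a finite set of edges, and let $V_1$ and $V_2$ be the sets of their left and right ends. Then
$$
|U|\leq\sum_{i=1}^D\langle\rho_{s_i}1_{V_1},1_{V_2}\rangle\leq\delta D\sqrt{|V_1||V_2|}\leq r\,(|V_1|+|V_2|).
$$
Give $r$ tokens to each vertex of the bipartite graph, and allow each edge to choose one of the $2r$ tokens at its ends. We have just checked Hall's condition. By the marriage theorem for arbitrary families of finite sets \cite{hall}, the edges can choose distinct tokens. Let $A$ consist of the edges that choose at their left end, and let $B$ consist of the others.
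\end{proof}

For $x\in\ell^p(\G)^D$ and $g\in\G$ define two vectors of $\C^D$ by
$$
L_gx=\big(x(g,i)\big)_{i\leq D},\qquad R_gx=\big(x(gs_i^{-1},i)\big)_{i\leq D},
$$
and consider the mixed norms
$$
\mathcal L_r(x)=\Big(\sum_{g\in\G}|L_gx|_r^p\Big)^{1/p},\qquad
\mathcal R_r(x)=\Big(\sum_{g\in\G}|R_gx|_r^p\Big)^{1/p}.
$$
The two scales meet at $r=p$:
\begin{equation}\label{meet}
\mathcal L_p(x)=\mathcal R_p(x)=D^{-1/p}\|x\|_p.
\end{equation}
At $r=2$ at least one of them is much larger.

\begin{lemma}\label{gap}
With $\delta$ and $s_1,\dots,s_D$ as in Lemma~\ref{orient} and $1\leq p<2$, one has
$$
D^{-1/p}\|x\|_p\leq\delta^{1/p-1/2}\big(\mathcal L_2(x)+\mathcal R_2(x)\big)\qquad(x\in\ell^p(\G)^D).
$$
\end{lemma}

\begin{proof}
By (\ref{meet}) and the triangle inequality, the left-hand side is at most $\mathcal L_p(1_Ax)+\mathcal R_p(1_Bx)$. Each of the vectors $L_g(1_Ax)$ and $R_g(1_Bx)$ has at most $\delta D$ nonzero coordinates. Apply (\ref{sparse}) to each of them.
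\end{proof}

The partition into $A$ and $B$ is not $\G$-invariant, but it does not appear in the conclusion of Lemma~\ref{gap} and we shall not use it again.

\subsection{An embedding that halves the rank}
We need the following form of Kashin's theorem \cite{kashin}; see also \cite[Chapter~6]{pisier}. There is an absolute constant $C$ such that every $\R^D$ has a subspace $E$ of codimension at most $D/4$ on which $|v|_2\leq C|v|_1$.

\begin{lemma}\label{local}
There is an absolute constant $K\geq1$ with the following property. For every $D\geq4$, with $m=\lfloor D/4\rfloor$, there are a real $m\times D$ matrix $\Phi$ and a number $M$ such that
$$
|v|_2\leq K|v|_1+M\|\Phi v\|_\infty\qquad(v\in\C^D).
$$
\end{lemma}

\begin{proof}
Choose $\Phi$ with kernel $E$ in $\R^D$. Write a real vector as $v=u+w$, with $u\in E$ and $w$ orthogonal to $E$. Then
$$
|v|_2\leq C|u|_1+|w|_2\leq C|v|_1+(C+1)|w|_2.
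$$
As $\Phi$ is injective on the orthogonal complement of $E$, the last term is bounded by a multiple of $\|\Phi w\|_\infty=\|\Phi v\|_\infty$. For complex $v$, separate real and imaginary parts and take $K=2C$.
\end{proof}

\begin{theorem}\label{embed}
Let $\G$ be non-amenable and $1\leq p_0<2$. There are $n\geq1$ and a homomorphism of finite type
$$
T:\ell^p(\G)^{2n}\longrightarrow\ell^p(\G)^n
$$
which is bounded below for every $p\in[1,p_0]$. In particular, its transpose maps $\ell^q(\G)^n$ onto $\ell^q(\G)^{2n}$.
\end{theorem}

\begin{proof}
Choose $\delta\in(0,1)$ so that $\delta^{1/p_0-1/2}\leq1/(4K)$. Take $D$ and $s_1,\dots,s_D$ from Lemma~\ref{orient}, and then $m$, $\Phi$ and $M$ from Lemma~\ref{local}. Define $T:\ell^p(\G)^D\to\ell^p(\G)^{2m}$ by
$$
(Tx)(g)=\big(\Phi L_gx,\ \Phi R_gx\big)\in\C^{2m}\qquad(g\in\G).
$$
This map commutes with left translations and is of finite type.

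Fix $p\in[1,p_0]$. Apply Lemma~\ref{local} to each $L_gx$, use $|v|_1\leq|v|_p$ and take $\ell^p$-norms over $g$. In view of (\ref{meet}) we get
$$
\mathcal L_2(x)\leq KD^{-1/p}\|x\|_p+M\|Tx\|_p.
$$
The same bound holds for $\mathcal R_2(x)$. Since $\delta^{1/p-1/2}\leq1/(4K)$, Lemma~\ref{gap} yields
$$
D^{-1/p}\|x\|_p\leq\frac12D^{-1/p}\|x\|_p+\frac{M}{2K}\|Tx\|_p.
$$
Hence $\|x\|_p\leq(M/K)D^{1/p}\|Tx\|_p$. Finally, put $n=2m$ and restrict $T$ to the first $2n\leq D$ coordinates.
\end{proof}

\subsection{A module that absorbs $\ell^p(\G)$}
Because $T$ has closed range, it can be iterated to produce an isomorphism.

\begin{theorem}\label{absorb}
Let $\G$ be non-amenable. If $1\leq p<2$, some $\ell^p(\G)^n$ has a submodule $W$ isomorphic to $W\oplus\ell^p(\G)$. If $2<p<\infty$, some $\ell^p(\G)^n$ has a quotient module with the same property.
\end{theorem}

\begin{proof}
Let $p<2$. Restricting the map of Theorem~\ref{embed} to $n+1$ coordinates gives an isomorphic embedding
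$$
J:\ell^p(\G)^n\oplus\ell^p(\G)\longrightarrow\ell^p(\G)^n,\qquad J(u,v)=J_1u+J_2v.
$$
Let $W$ be the closed linear span of the vectors $J_1^kJ_2v$, where $k\geq0$ and $v\in\ell^p(\G)$. It is a submodule, it is stable under $J_1$ and it contains the range of $J_2$. So $J$ maps $W\oplus\ell^p(\G)$ into $W$.

The image of $W\oplus\ell^p(\G)$ is closed, since $J$ is bounded below. It contains $J_2v=J(0,v)$, and it contains $J_1^kJ_2v=J(J_1^{k-1}J_2v,0)$ for $k\geq1$. Hence it is all of $W$. The case $p>2$ follows by duality.
\end{proof}

Thus an isomorphism invariant on $\SQ_p$ which takes values in any abelian group, and which is additive merely on direct sums, must vanish on $\ell^p(\G)$.

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{functor} shows that (a) implies (b). It is clear that (b) implies both (c) and (d). By Theorem~\ref{absorb}, (d) implies (a).

Finally, suppose that $d$ is as in (c) and that $\G$ is not amenable. If $p<2$, the submodule $W$ of Theorem~\ref{absorb} satisfies $d(W)=d(W)+1$, which is absurd. If $p>2$, Theorem~\ref{embed} provides an exact sequence
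$$
0\longrightarrow N\longrightarrow\ell^p(\G)^n\longrightarrow\ell^p(\G)^{2n}\longrightarrow0,
$$
and we get $d(N)=-n$, which is absurd too.
\end{proof}

Here is a consequence for the invariant $\dim_{\Sigma,\ell^p}$ that Hayes attaches to a sofic approximation $\Sigma$. We use two of its properties, both proved in \cite{h1}. It does not increase under homomorphisms with dense range, and it takes the value $k$ on $\ell^p(\G)^k$ when $1\leq p\leq2$.

\begin{corollary}
Let $\G$ be sofic and non-amenable, and let $1\leq p<2$. Some $\ell^p(\G)^n$ has a submodule $W$ such that $\dim_{\Sigma,\ell^p}(W,\G)=\infty$ for every $\Sigma$.
\end{corollary}

\begin{proof}
The module $W$ of Theorem~\ref{absorb} is isomorphic to $W\oplus\ell^p(\G)^k$ for every $k$, so it maps onto $\ell^p(\G)^k$.
\end{proof}

\subsection{The role of the twisting}
We close by checking that the extension behind these examples is not a direct sum.

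\begin{proposition}
Let $T$ be as in Theorem~\ref{embed} and $1\leq p\leq p_0$. The sequence of modules
$$
0\longrightarrow\ell^p(\G)^{2n}\stackrel{T}{\longrightarrow}\ell^p(\G)^n\longrightarrow\ell^p(\G)^n/\ran T\longrightarrow0
$$
does not split.
\end{proposition}

\begin{proof}
Suppose $S$ is a homomorphism with $ST=I$, and write $S(t,u)=(S\delta_u)(t)$ for its matrix. Its columns are $p$-summable. By equivariance,
$$
S\big((g,i),(h,j)\big)=S\big((h^{-1}g,i),(e,j)\big),
$$
so each row $\eta_t=S(t,\cdot)$ is $p$-summable as well. In particular $\eta_t\in\ell^2(\G)^n$.

The identity $x(t)=\langle Tx,\eta_t\rangle$ holds for finitely supported $x$. By continuity it holds for all $x\in\ell^2(\G)^{2n}$. Thus $T$ is injective from $\ell^2(\G)^{2n}$ to $\ell^2(\G)^n$, which the von Neumann dimension forbids.
\end{proof}

\end{document}
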